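# Hitchin representations are dense in the space of geodesic currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every geodesic current on a closed surface is a rescaled limit of currents of Hitchin representations into $\mathrm{PSL}_n(\mathbb R)$, as $n\to\infty$. This answers a question of Mirzakhani recorded by Labourie and Wentworth. In particular, the marked length spectrum of any negatively curved metric is a uniform limit of rescaled Hitchin length spectra.

## 1. Introduction

Let $S$ be a closed oriented surface of genus at least 2, with a fixed hyperbolic metric, and let $\Gamma=\pi_1(S)$. Let $\mathcal C(S)$ be Bonahon's space of unoriented geodesic currents, with intersection form $\iota$. For a Hitchin representation $\rho\in\mathrm{Hit}_n(S)$ and $\gamma\ne1$, let $\ell^\rho_1(\gamma)>\dots>\ell^\rho_n(\gamma)$ be the logarithms of the moduli of the eigenvalues of $\rho(\gamma)$. By [La2, MZ] there is a current $\mu_\rho$ with
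$$\iota(\mu_\rho,\gamma)=\ell^\rho_1(\gamma)-\ell^\rho_n(\gamma)=\ell_1^\rho(\gamma)+\ell_1^\rho(\gamma^{-1}).$$

Labourie [La2] asked what the closure of the union of all Hitchin components is, and whether it contains the negatively curved metrics. Mirzakhani asked the following version of his question [LW, Introduction]: *are the geodesic currents arising from Hitchin representations dense in the space of all geodesic currents?* Rescaling must be allowed, because the collar lemma [LZ] keeps the currents $\mu_\rho$ away from $0$.

**Previous results.** The strongest general result I know is due to Labourie and Wentworth [LW]. For finitely many distinct primitive classes $\gamma_j$, they showed that the vectors $(\ell_1^\rho(\gamma_j))_j$, taken over all ranks, form a set with nonempty interior.

Particular limits are also known. They include measured laminations [Bo2] and the currents of cubic differentials [LTW, Re]. Reid [Re] showed that for fixed $n$ the boundary currents obey a restriction on self-crossings that depends on $n$. Jyothis and Martínez-Granado [JM] showed that currents of negatively curved metrics are not dense, whereas positive combinations of hyperbolic currents pushed down from finite covers are dense.

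**New results.**

**Theorem 1.** *For every $\mu\in\mathcal C(S)$ there are $\rho_n\in\mathrm{Hit}_n(S)$ and $t_n>0$, for $n\ge2$, such that $t_n\mu_{\rho_n}\to\mu$. They can be chosen so that $t_n\ell_1^{\rho_n}(\gamma)\to\frac12\iota(\mu,\gamma)$ for every $\gamma\neq1$.*

**Corollary 2.** *Let $g$ be a negatively curved metric on $S$ and let $\varepsilon>0$. For every sufficiently large $n$ there are $\rho\in\mathrm{Hit}_n(S)$ and $t>0$ with*
$$(1-\varepsilon)\ell_g(\gamma)\le t\big(\ell^\rho_1(\gamma)-\ell^\rho_n(\gamma)\big)\le(1+\varepsilon)\ell_g(\gamma)\qquad\text{for all }\gamma\ne1 .$$
*The same holds with $\ell_g$ replaced by $\iota(\mu,\cdot)$ for any filling current $\mu$.*

This answers Mirzakhani's question. It also answers Labourie's at the level of length spectra up to scale. I make no claim about the topology of his infinite-dimensional character variety, or about asymmetric limit spectra.

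Fix an oriented separating simple closed geodesic $a$. We will prove the following statement.

**Theorem 3.** *Let $c$ be a primitive closed geodesic with $\iota(a,c)>0$. Let $\Sigma\subset\Gamma\setminus\{1\}$ be finite and let $\varepsilon>0$. For all large $n$ there is $\rho\in\mathrm{Hit}_n(S)$ with*
$$\big|n^{-2}\ell_1^\rho(\gamma)-\tfrac12\iota(c,\gamma)\big|\le\varepsilon\qquad(\gamma\in\Sigma).$$

*Deduction of Theorem 1 and Corollary 2.* We use the following standard facts [Bo1, Bo2, Ot].

- The form $\iota$ is continuous, and multiples of closed geodesics are dense in $\mathcal C(S)$.
- The currents having intersection at most 1 with a fixed filling curve form a compact set.
- A current is determined by its intersection numbers with closed curves.
- The function $\ell_g$ is the intersection function of a filling current.

The condition $\iota(a,\cdot)>0$ is open and dense, so multiples of curves $c$ as in Theorem 3 are dense. A diagonal argument gives $t_n\ell_1^{\rho_n}\to\frac12\iota(\mu,\cdot)$ pointwise. The sequence $t_n\mu_{\rho_n}$ is then relatively compact, and $\mu$ is its only limit point. If $\mu$ is filling, then $\iota(t_n\mu_{\rho_n},\nu)/\iota(\mu,\nu)\to1$ uniformly on the compact space of projective currents $[\nu]$. ∎

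**Method.** Dreyer [Dr] writes $\ell_k^\rho(\gamma)$ as the integral along $\gamma$ of a local quantity defined up to a coboundary, which makes it a continuous function of currents. He evaluates it on leaves that spiral onto a closed leaf by subtracting the periodic part.

Our first step resembles this. We write $\frac12\iota(c,\cdot)$ as a sum of local terms modulo a coboundary, renormalized along spiralling leaves (§§2, 3, 6). We then build a Hitchin representation with nearly those local terms (§§4, 5).

## 2. Levels in a finite family of strands

Let $P$ be a finite set with two total orders, given by coordinates $\eta$ and $\xi$. We call its elements *strands*. They should be pictured as chords with backward endpoint $\eta$ and forward endpoint $\xi$, both increasing from left to right.

Suppose $\xi(s)<\xi(s')$. We write $s\lhd s'$ if $\eta(s)<\eta(s')$. Otherwise we write $s\prec s'$ and say that the strands *cross*. Both relations are partial orders.

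The next lemma is a version of known results on floorplans [WKC, Fe]. The proof is the entropy splitting argument of [CKLMS].

**Lemma 4.** *Let $w_s>0$ have sum $W$. There is a unique tiling of $[0,W]\times[0,1]$ by rectangles $R_s$ of area $w_s$ such that $R_s$ lies entirely to the left of $R_{s'}$ when $s\lhd s'$, and entirely below $R_{s'}$ when $s\prec s'$.*

*Proof.* Maximize $\sum w_s\log h_s$ over positive vectors $h$ whose sum on every $\prec$-chain is at most 1. A $\lhd$-chain $Z$ meets each $\prec$-chain at most once. We may therefore differentiate in the direction $\mathbf 1_Z-h$, which gives $\sum_Zw_s/h_s\le W$.

Give $R_s$ height $h_s$ and width $w_s/h_s$, and place it as low and as far left as the two orders allow. The rectangles have disjoint interiors, lie in $[0,W]\times[0,1]$, and have total area $W$. So they tile it.

Given two tilings, combine the horizontal projections of one with the vertical projections of the other. The resulting rectangles have disjoint interiors, so
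$$\sum w_s(h_s/h'_s+h_s'/h_s)\le2W.$$
Hence $h=h'$. The tiles on a generic vertical line form a $\prec$-chain of total height 1, so each tile is as low as possible. Likewise it is as far left as possible. ∎

Take all weights equal to 1. A *particle* is a pair $p=(s,u)\in P\times(0,1)$. If $R_s$ occupies the heights $[\alpha,\beta]$, the *level* of $p$ is $\kappa_P(p)=\alpha+u(\beta-\alpha)$. For $Q\subset P$, let $m_Q$ be the product of counting measure and Lebesgue measure on the particles of $Q$.

Since the rectangles tile, $m_P\{\kappa_P<x\}=x|P|$. Define the *offset*
$$\Phi_P(Q,x)=m_Q\{\kappa_P<x\}-x|Q|=m_{P\setminus Q}\{\kappa_P>x\}-(1-x)|P\setminus Q|.\tag{1}$$

A *left move* $P\to P'$ either deletes a final segment for the order $\xi$ (a *split*) or adds a final segment for the order $\eta$ (a *merge*). A *right move* is defined in the same way with initial segments.

**Lemma 5.** *Let $P\to P'$ be a move, and let $p,p'$ be particles of $P\cap P'$.*

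*(a) A left move does not lower any level, and a right move does not raise any level.*

*(b) If $\xi(p)<\xi(p')$ and $\kappa_P(p)<\kappa_P(p')$, then $\kappa_{P'}(p)<\kappa_{P'}(p')$.*

*Proof.* Part (b) is clear for crossing strands. So let $p=(s,u)$ and $p'=(s',u')$ with $s\lhd s'$. We claim:

> Deleting the strand $s_0$ with largest $\xi$ preserves the relation $\kappa(p)\le\kappa(p')$.

The claim implies the lemma, as follows. By increasing $u$ slightly, we see that the strict relation is preserved too. Exchanging $\eta$ and $\xi$ replaces $\kappa$ by $1-\kappa$, and the contrapositive of the resulting claim is (b) for left merges. Reversing both orders gives (b) for right moves.

For (a), adjoin a strand that is smallest in both orders. Its tile is a full column, and the other levels are unchanged. Applying (b) to its particles proves (a) for left moves. Right moves are symmetric.

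To prove the claim, let the weight of $s_0$ decrease linearly from 1 to 0. Its tile always occupies the top right corner. By uniqueness and compactness, the tiling varies continuously, also at the final time. It also varies semialgebraically. So, apart from finitely many times, the coordinates of the tiles are smooth and all equalities between them persist locally. Fix such a time.

On each tile, let $(v^1,v^2)$ be the velocity field of its affine motion. Its divergence is zero, except on $R_{s_0}$, where it is a negative constant. Regard the tiling as a graph whose vertices are the corners of tiles. On each interior edge define an affine function, the *slip*:
$$\sigma=v^2_{\rm right}-v^2_{\rm left}\ \text{ on vertical edges},\qquad \sigma=v^1_{\rm above}-v^1_{\rm below}\ \text{ on horizontal edges}.$$

The slip vanishes at an end of an edge if both adjacent tiles have a corner there. The only other case is the crossbar of a T-junction, and there the slips of the two collinear edges agree.

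At an interior vertex, the sum of the outgoing derivatives of $\sigma$ is
$$\mathrm{div}_{NE}-\mathrm{div}_{NW}-\mathrm{div}_{SE}+\mathrm{div}_{SW},$$
where the subscripts refer to the four adjacent quadrants. This is at most $0$, because $R_{s_0}$ is the top right tile.

We show that $\sigma\ge0$ by a maximum principle, suggested by the random walks on T-graphs of [KS]. Let $f=\max(-\sigma,0)$. It is convex on each edge, so the two outgoing derivatives at the ends of an edge have sum at most $0$.

At each vertex, on the other hand, the outgoing derivatives of $f$ have sum at least $0$. This is clear if $f$ vanishes there on every incident edge. Otherwise the vertex is a T-junction with $\sigma<0$ on the crossbar, and each outgoing derivative of $f$ is at least that of $-\sigma$.

Summing in both ways shows that all these sums are zero. In particular $f$ is affine on each edge. Suppose $f\not\equiv0$, and take an extreme point of the convex hull of its support. This is a vertex, and it is not a T-junction with $f>0$ on the crossbar. So $f$ vanishes there on every incident edge, and has positive derivative along at least one. This is a contradiction.

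Thus $v^2$ is nondecreasing along horizontal lines. Let $\theta$ be the relative height of the level $\kappa(p)$ in the tile $R_{s'}$. Then $\dot\theta\le0$ whenever $0<\theta<1$. So the inequality $\theta\le u'$ persists, which proves the claim. ∎

**Lemma 6.** *Suppose each strand crosses at most $d$ others, and put $\Lambda=2d+2$. Then every tile has height at least $1/(d+1)$. If $Q$ is an initial segment for $\xi$ or for $\eta$, then $\Phi_P(Q,\cdot)$ is $\Lambda$-Lipschitz and vanishes at $0$ and $1$.*

*Proof.* The vertical strip through $R_s$ is covered by $R_s$ and the tiles of strands crossing $s$. So $R_s$ has width at most $d+1$.

Assume $\emptyset\ne Q\ne P$. Let $X^+$ be the largest abscissa of a tile of $Q$, attained by $s$. Let $X^-$ be the smallest abscissa of a tile outside $Q$, attained by $s'$. A strand $s''$ whose tile meets the strip $X^-<X<X^+$ must equal or cross one of $s,s'$. Otherwise $s'\lhd s''\lhd s$, which is impossible.

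Hence $X^+-X^-\le\Lambda$. The total width of the tiles of $Q$ at any generic height lies in $[X^-,X^+]$, and so does its mean $|Q|$. The difference of these two numbers is the derivative of $\Phi_P(Q,\cdot)$. ∎

## 3. Levels along a lamination

Fix $c$ as in Theorem 3. Choose a maximal geodesic lamination with finitely many leaves whose only closed leaf is $a$, and lift it to $\mathbb H^2$. Choose the directions of spiralling so that every endpoint of an isolated leaf is the positive endpoint of a lift of $a$. We call these points *vertices*.

Let $A$ be a vertex, $\tilde a$ the corresponding lift, and $a_A$ the generator of its stabilizer that translates towards $A$. The isolated leaves ending at $A$ form two bi-infinite sequences, one on each side of $\tilde a$. We call them *half-fans*. Each is shifted by $a_A$, and $a_A^{-j}e\to\tilde a$ for each of its leaves $e$.

From now on a *strand* is a lift of $c$ with either orientation. Distinct lifts have no common endpoint, and no strand shares an endpoint with a leaf. For a co-oriented isolated leaf $e$, let $P_e$ be the set of strands crossing $e$ in the positive direction. It carries the two orders $\eta,\xi$.

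A *passage* $t=(e,f)$ is an ordered pair of distinct isolated leaves with a common vertex $A$, both co-oriented in the direction from $e$ to $f$. It is *left* or *right* according to the side on which $A$ lies. It is a *turn* if $e$ and $f$ are sides of one triangle.

Put $P_t=P_e\cap P_f$. Then $P_e\to P_t$ is a split and $P_t\to P_f$ is a merge, both left or both right according to $t$. We call the sets $P_e$ and $P_t$ *boxes*.

The angles between $c$ and the lamination are bounded below, by compactness. So two crossing strands of $P_e$ meet $e$ at bounded distance from each other. Hence there is a single $d$ such that each strand of a box crosses at most $d$ others in that box. We fix $d$ and $\Lambda=2d+2$.

### Levels and offsets

A box $P$ consists of all strands from an open arc $I$ to an open arc $J$. For $u\in I$ and $v\in J$, the truncation $P^{u,v}=\{\eta>u,\ \xi<v\}$ is finite. Let $u$ tend to the left end of $I$ and $v$ to the right end of $J$. By Lemma 5(a), the levels $\kappa_{P^{u,v}}$ decrease. Call their limit $\kappa_P$.

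A *standard cut* of $P$ is a subset $\{\xi<\xi_0\}$ with $\xi_0\in J$, or $\{\eta<\eta_0\}$ with $\eta_0\in I$. Any two differ by finitely many strands. A *cut* is a subset that differs from them by finitely many strands. For a cut $Q$, put
$$\Phi_P(Q,x)=\liminf_{u,v}\Phi_{P^{u,v}}(Q\cap P^{u,v},x).$$
We write $\kappa_e,\kappa_t,\Phi_e,\Phi_t$ for these functions on $P_e$ and $P_t$. They are $\Gamma$-equivariant and have the following properties.

**(P1)** On each strand, $\kappa_P$ is affine with slope at least $1/(d+1)$. If $s\prec s'$, the levels of $s$ lie below those of $s'$.

**(P2)** Lemma 5 holds for the two moves of a passage, with a weak inequality in the conclusion of (b).

**(P3)** For a standard cut $Q$, the function $\Phi_P(Q,\cdot)$ is $\Lambda$-Lipschitz and vanishes at $0$ and $1$. For any cut $Q$ and finite set $F$,
$$\Phi_P(Q\sqcup F,x)=\Phi_P(Q,x)+m_F\{\kappa_P<x\}-x|F|.$$

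**(P4)** If $P\to P'$ is a left move of a passage and $Q$ is a cut of both boxes, then $\Phi_P(Q,\cdot)\ge\Phi_{P'}(Q,\cdot)$. For a right move the same holds for two cuts with equal complements.

Properties (P1) and (P3) follow from Lemma 6 and the definitions. For (P2) and (P4), use the same $u$ in both boxes for a left move, and the same $v$ for a right move. Use the same value of the other parameter too when the corresponding arcs coincide. The truncations are then related by a finite move. Near the limit, the cut (or its complement) has the same truncation in both boxes. Now apply Lemma 5 and (1).

**Mirror convention.** These properties are symmetric under exchanging left and right, replacing levels $x$ by $1-x$, and replacing cuts by their complements. By (1), offsets keep their values under this exchange. We state everything for left passages and use the mirror statements for right ones. Thus functions attached to a passage use levels measured from its vertex.

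**Lemma 7.** *Let $t=(e,f)$ be a left passage at $A$, and let $Q$ be a cut of $P_t$. Let $(P,P')$ be one of $(P_e,P_t)$, $(P_t,P_f)$, $(P_e,P_f)$. Then*
$$\Phi_P(Q,x)-\Phi_{P'}(Q,x)=m_Q\{\kappa_P<x<\kappa_{P'}\}+\omega_{P,P'}(x),\tag{2}$$
*where $\omega_{P,P'}$ is nonnegative, $2\Lambda$-Lipschitz, and independent of $Q$. Moreover:*

*(a) If $e$ and $f$ are in the same half-fan, all three functions $\omega$ vanish.*

*(b) Otherwise $\omega_{P_e,P_f}$ is a function $\omega^+$ independent of $e,f,A$. If $e$ and $f$ tend to $\tilde a$ with $Q$ fixed, then $m_Q\{\kappa_e<x<\kappa_f\}\to0$ uniformly in $x$.*

*Proof.* When $\xi_0$ is close to $A$, the cut $Q_0=\{\xi<\xi_0\}$ is the same set in the three boxes and lies in $Q$. By (P2) and (P3), the left side of (2) equals
$$m_{Q\setminus Q_0}\{\kappa_P<x<\kappa_{P'}\}+\big(\Phi_P(Q_0,x)-\Phi_{P'}(Q_0,x)\big).$$
The bracket is nonnegative by (P4), is $2\Lambda$-Lipschitz, and vanishes at $0$. It decreases as $\xi_0\to A$. Its limit is $\omega_{P,P'}$.

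These functions are additive along consecutive passages. So, for $j>0$, equivariance gives
$$j\,\omega_{P_e,P_{a_A^{-1}e}}=\omega_{P_e,P_{a_A^{-j}e}}\le2\Lambda$$
when $e$ precedes $\tilde a$. The same argument with $a_A$ in place of $a_A^{-1}$ applies in the other half-fan. Nonnegativity and additivity now give (a). They also give the first assertion of (b), since $\Gamma$ is transitive on vertices.

As $e,f\to\tilde a$, the levels $\kappa_e$ increase to a limit $\kappa^-$ and the levels $\kappa_f$ decrease to a limit $\kappa^+\ge\kappa^-$. Both limits are $a_A$-invariant functions on the particles crossing $\tilde a$ in the given direction. The set $Q$ contains infinitely many translates of each such strand, while $m_Q\{\kappa^-<x<\kappa^+\}<\infty$ for all $x$ by (2). Hence $\kappa^-=\kappa^+$.

The functions $m_Q\{\kappa_e<x<\kappa_f\}$ therefore decrease to $0$. They are continuous by (2), so Dini's theorem applies. ∎

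Let $\omega^-$ be the mirror counterpart of $\omega^+$ for right passages.

### The kernel of a turn

Let $\Delta=\{0\le x\le y\le1\}$. A *cost* is a continuous function $C$ on $\Delta$ with $C(0,\cdot)=C(\cdot,1)=0$ and
$$C(x',y)-C(x,y)\ \ge\ C(x',y')-C(x,y')\qquad(x\le x'\le y\le y').\tag{3}$$
A cost is nondecreasing in its first variable and nonincreasing in its second. Two costs $C,C'$ are *balanced* if $C(x,x)=C'(1-x,1-x)$.

For a left turn $t=(e,f)$ define the split and merge costs
$$C_t^{\rm s}(x,z)=m_{P_t}\{\kappa_e<x,\ \kappa_t>z\},\qquad C_t^{\rm m}(z,y)=m_{P_t}\{\kappa_t<z,\ \kappa_f>y\}.$$
The set $P_t$ is a standard cut of all three boxes, and $\Phi_t(P_t,\cdot)=0$. So Lemma 7(a) gives
$$C_t^{\rm s}(x,x)=\Phi_e(P_t,x),\qquad C^{\rm m}_t(y,y)=-\Phi_f(P_t,y).\tag{4}$$

**Lemma 8.** *The split costs of the two turns entering a triangle through a given side form a balanced pair of costs. So do the merge costs of the two turns leaving through a given side. Each of these costs is a uniform limit of larger Lipschitz costs with the same values on the diagonal.*

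*Proof.* The boxes of the two turns partition the box of the side. So balance follows from (4) and its mirror image. The boundary conditions and (3) are immediate.

Let $C$ be one of these functions, and let $C_F$ be the contribution of a finite set $F$ of strands. By (P1), $C_F$ is a Lipschitz cost. By (4), the function $\tau(z)=C(z,z)-C_F(z,z)$ is Lipschitz. It tends uniformly to $0$ as $F$ grows, by Dini's theorem. Clearly
$$C_F(x,y)\le C(x,y)\le C_F(x,y)+\min_{[x,y]}\tau .$$
The last term satisfies (3), because
$$\min_{[x',y]}\tau-\min_{[x,y]}\tau=\Big(\min_{[x',y]}\tau-\min_{[x,x']}\tau\Big)_+$$
is nonincreasing in $y$. So the upper bound is the required approximation. In particular $C$ is continuous. ∎

For functions on $\Delta$, put $(V*V')(x,y)=\max_{x\le z\le y}\big(V(x,z)+V'(z,y)\big)$. The *kernel* of a turn $t$ is $U_t=K_t^{\rm s}*K_t^{\rm m}$, where
$$K_t^{\rm s}(x,z)=C_t^{\rm s}(x,x)-C_t^{\rm s}(x,z),\qquad K_t^{\rm m}(z,y)=C_t^{\rm m}(y,y)-C_t^{\rm m}(z,y).$$

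## 4. Positive triples of flags with prescribed kernels

Put $N=n-1$ and $x_i=i/N$. An *array* is a spanning family of vectors $w_{ijk}\in\mathbb R^n$, indexed by nonnegative integers with $i+j+k=N$, that satisfies relations
$$\mathsf p_{ijk}\,w_{i+1,j,k}+\mathsf q_{ijk}\,w_{i,j+1,k}+\mathsf r_{ijk}\,w_{i,j,k+1}=0\qquad(i+j+k=N-1)$$
with positive coefficients. Any positive coefficients can occur. The vectors on each side of the index triangle form a basis. Read from a corner, the two adjacent side bases define the same flag.

We use two standard facts [FG, §9]. The triples of flags obtained in this way are exactly the positive triples. The annihilators of a positive triple form a positive triple.

A *frame* is a positive triple together with its three side bases, in which each vector may be rescaled and is taken up to sign. For distinct sides $e,f$, index both bases by $0,\dots,N$ starting from the common corner. Let $M^{ef}_{ij}$ be the absolute value of the coefficient of $e_i$ in $f_j$. This matrix is upper triangular.

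Solving the relations row by row expresses $M^{ef}_{ij}$ as a sum over lattice paths. Each term is a product of at most $N$ ratios of coefficients, times a ratio of two rescaling factors. There is no cancellation, because an array vector at distance $j$ from the side $e$ has all its coordinates of sign $(-1)^j$.

Consider a family of six Lipschitz functions $V^{ef}$ on $\Delta$ that vanish on the diagonal. Call it *realizable* if there is a constant $R$ such that, for all large $n$, some frame satisfies
$$\begin{aligned}\log M^{ef}_{ij}&\le n^2V^{ef}(x_i,x_j)+Rn&&(0\le i\le j\le N),\\ \log M^{ef}_{ij}&\ge n^2V^{ef}(x_i,x_j)-Rn&&(R\le i\le j\le N-R).\end{aligned}\tag{5}$$

**Proposition 9.** *Fix a triangle of the lamination. For every $\varepsilon_1>0$ there is $B$ with the following property. For every $\varepsilon_2>0$ there is a realizable family $(V_t)$, indexed by the six turns of the triangle, with*
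$$U_t-\varepsilon_1\le V_t\le U_t+\varepsilon_2,\qquad V_t(x,y)\le B(y-x).$$
*The frames can be chosen so that all six matrices have diagonal entries equal to 1.*

It will matter that $B$ does not depend on $\varepsilon_2$. The proof occupies the rest of this section.

### Operations on realizable families

The zero family is realizable: take all coefficients equal to 1, so that $1\le M_{ij}^{ef}\le2^N$ for $i\le j$.

Passing to dual bases replaces $M^{ef}_{ij}$ by $M^{fe}_{N-j,N-i}$. So if $V$ is realizable, then so is its *dual* $V^{fe}(1-y,1-x)$.

**Lemma 10.** *Let $V$ be realizable, name the sides $e,e',f$, and let $\Psi$ be Lipschitz on $[0,1]$. Put*
$$\hat V^{ef}(x,y)=\max_{x\le z\le y}\big(V^{ef}(x,z)+\Psi(y)-\Psi(z)\big).$$
*Define $\hat V^{e'f}$ likewise using $\Psi(1-\cdot)$, and leave the other four functions unchanged. Suppose that $\hat V^{ef}(x,1)\le V^{ee'}(1-x,1)$, and that the same holds with $e,e'$ exchanged. Then $\hat V$ is realizable.*

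*Proof.* Take a frame in dimension $n$. Index the basis $f_i$ from the corner $e\cap f$, and scale the array so that these are its side vectors. Add a new row $\hat f_0,\dots,\hat f_n$, forming a basis of $\mathbb R^{n+1}$, by the relations
$$f_i+p_i\hat f_i+\hat f_{i+1}=0,\qquad \log p_i=n^2\Big(\Psi\big(\tfrac{i+1}n\big)-\Psi\big(\tfrac in\big)\Big)=O(n).$$
The side $e$ gains the vector $\hat f_0$, and the side $e'$ gains $\hat f_n$. With entries outside the index range taken to be zero, we have $\hat M^{fe}_{00}=1$ and
$$\begin{gathered}\hat M^{ef}_{0j}=p_0\cdots p_{j-1},\qquad \hat M^{ef}_{ij}=\sum_{k=i-1}^{j-1}M^{ef}_{i-1,k}\,p_{k+1}\cdots p_{j-1}\quad(i\ge1),\\ \hat M^{fe}_{ij}=p_iM^{fe}_{i,j-1}+M^{fe}_{i-1,j-1}\quad(j\ge1).\end{gathered}$$
Since all functions are Lipschitz, shifting an index or the dimension by one changes the exponents in (5) by $O(n)$. So these two matrices satisfy (5) for $\hat V$, with a larger $R$. The same computation from the other end treats $e'$.

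The matrix $\hat M^{ee'}$ is $M^{ee'}$ bordered by a new last column. That column is the last column of $\hat M^{ef}$ in reverse order. Only the upper bound in (5) is required for it, and this follows from the hypothesis. The matrix $\hat M^{e'e}$ is symmetric. ∎

A *wall sequence* $\psi=(\psi_1,\dots,\psi_q)$ consists of nonnegative Lipschitz functions on $[0,1]$ that vanish at $0$ and $1$. Its kernel is
$$L_\psi(x,y)=\max_{x\le z_1\le\dots\le z_q\le y}\ \sum_j\big(\psi_j(y)-\psi_j(z_j)\big).$$
This is nonnegative and nonincreasing in $x$, and $L_\psi(0,y)=\sum_j\psi_j(y)$.

Suppose a wall sequence is given on each side $f$. Let $L^{ef}$ be its kernel in the coordinate measured from $e\cap f$. We call $(L^{ef})$ a *wall family*.

**Lemma 11.** *If $V$ is the dual of a wall family and $L$ is a wall family, then $(V^{ef}*L^{ef})$ is realizable.*

*Proof.* First let $V$ be any realizable family that is nondecreasing in the second variable and satisfies $V^{ef}(x,1)=V^{ee'}(1-x,1)$ for every naming of the sides. Apply Lemma 10 on the side $f$ successively with $\Psi=\psi_1+\dots+\psi_k$, for $k=1,\dots,q$. After $k$ steps, $V^{ef}$ has become
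$$\max_{x\le z_1\le\dots\le z_k\le y}\Big(V^{ef}(x,z_1)+\sum_{j\le k}\big(\psi_j(y)-\psi_j(z_j)\big)\Big).$$
At $y=1$ this equals $V^{ef}(x,1)$, so the hypothesis of Lemma 10 holds at every step. For $k=q$ it equals $V^{ef}*L^{ef}$. Treating the three sides in turn shows that $V*L$ is realizable.

Taking $V=0$ shows that wall families are realizable, and hence so are their duals. The dual of a wall family satisfies the two assumptions just made, by the listed properties of $L_\psi$. ∎

### Approximating a balanced pair by walls

**Lemma 12.** *Let $C,C'$ be balanced Lipschitz costs, and put $K(x,y)=C(y,y)-C(x,y)$. For every $\varepsilon_1>0$ there is $B$ such that, for every $\varepsilon_2>0$, some wall sequence $\psi$ satisfies*
$$K-\varepsilon_1\le L_\psi\le K+\varepsilon_2,\qquad L_\psi(x,y)\le B(y-x),$$
*while $\psi(1-\cdot)$ satisfies the same inequalities for $C'$.*

*Proof.* Put $g(z)=C(z,z)$. Fix a large integer $H$, and put $y_k=k/H$ for $0\le k\le H$. Define
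$$\chi_k(z)=C(y_k,\max(z,y_k)),\qquad \chi_k'(z)=C'(y_k,\max(1-z,y_k)).$$
The $\chi_k$ are nonincreasing and the $\chi'_k$ are nondecreasing. For a small $\delta>0$ and an integer $q\ge\max g/\delta$, put
$$\psi_j(z)=\min\Big\{\delta,\ \big(g(z)-j\delta\big)_+,\ 2\min_\chi|\chi(z)-j\delta|\Big\},$$
where $\chi$ ranges over all the $\chi_k$ and $\chi_k'$. Use these walls in the order $j=q,q-1,\dots,0$. The construction is symmetric in $C$ and $C'$, so we treat only $C$. Implied constants below depend only on $C$ and $C'$.

At a given $z$, each $\chi$ affects at most one wall, and $0<g(z)-j\delta<\delta$ for at most one $j$. Therefore
$$g-O(H\delta)\le\sum_j\psi_j\le g,\qquad \sum_j|\psi_j'|=O(H)\ \text{ almost everywhere}.$$
The second estimate gives $L_\psi(x,y)\le B(y-x)$ with $B=O(H)$, independently of $\delta$.

*Lower bound.* If $[x,y]$ contains no $y_k$, then $K(x,y)=O(1/H)$ while $L_\psi\ge0$. Otherwise let $y_k$ be the first one it contains. Choose the points $z_j$ as follows.

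- If $j\delta\ge g(y_k)$, take $z_j=y_k$.
- If $\chi_k(y)\le j\delta<g(y_k)$, take $z_j\in[y_k,y]$ with $\chi_k(z_j)=j\delta$.
- If $j\delta<\chi_k(y)$, take $z_j=y$.

These points are in the required order, and $\psi_j(z_j)=0$ in the first two cases. So $\sum\psi_j(z_j)\le C(y_k,y)+\delta$. Hence $L_\psi\ge K-O(1/H+H\delta)$.

*Upper bound.* Fix $x\le z_q\le\dots\le z_0\le y$. For $z\in[x,y]$ and $s\ge0$, let $u$ be the largest point of $[0,x]$ with $C(u,z)\le s$, and put $\Theta(z,s)=C(u,y)$. By (3), $\Theta$ is nondecreasing in both variables and 1-Lipschitz in $s$. Also by (3),
$$\begin{gathered}\Theta(z,0)=0,\qquad \Theta(z,s)=C(x,y)\ \text{ if }s\ge g(z),\\ \Theta(z,\chi_k(z))=C(\min(y_k,x),y)\ \text{ if }z\ge y_k .\end{gathered}$$

Put $\theta_j=\Theta(z_j,j\delta)$. Then $\theta_q=C(x,y)$, $\theta_0=0$ and $\theta_{j-1}\ge\theta_j-\delta$. So the intervals $[\theta_j-\delta,\theta_j]$ cover $[0,C(x,y)]$.

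If $\psi_j(z_j)<\delta$, then one of the following holds.

- We have $g(z_j)<(j+1)\delta$. Then $\theta_j$ is within $\delta$ of $C(x,y)$.
- We have $|\chi_k(z_j)-j\delta|<\delta/2$ with $z_j\ge y_k$. Then $\theta_j$ is within $\delta$ of $C(\min(y_k,x),y)$.
- The number $j\delta$ is less than $\delta/2$ from some $\chi_k'(z_j)$ or some constant $g(y_k)$. For each of these $2H+2$ possibilities this happens for at most one $j$, because $\chi_k'$ is nondecreasing.

The intervals of all such $j$ therefore cover a set of length $O(H\delta)$. Every other $j$ has $\psi_j(z_j)=\delta$. Hence $\sum\psi_j(z_j)\ge C(x,y)-O(H\delta)$, and so $L_\psi\le K+O(H\delta)$.

Choose $H$ in terms of $\varepsilon_1$, and then choose $\delta$. ∎

### Proof of Proposition 9

Use Lemma 8 to replace all costs by slightly larger Lipschitz costs with the same diagonals. This lowers $K^{\rm s}_t$ and $K^{\rm m}_t$ by an amount that we make small in terms of $\varepsilon_1$.

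Apply Lemma 12 to the three pairs of merge costs. Apply it also to the reflections $C(1-y,1-x)$ of the three pairs of split costs, which are again balanced costs. This approximates $(K^{\rm m}_t)$ by a wall family and $(K^{\rm s}_t)$ by the dual of a wall family. Lemma 11 gives a realizable family $(V_t)$ with the stated bounds, after adjusting the constants.

It remains to correct the diagonals. The array has three families of *lines*, on each of which one of the three indices is constant. Order the sides cyclically as $e,f,e'$. Each diagonal entry of $M^{ef}$, $M^{fe'}$ or $M^{e'e}$ is the weight of the single path along a line $l$. Let $\beta_l$ be its logarithm.

We have $M^{ef}_{ii}M^{fe}_{ii}=1$, so (5) gives $\beta_l=O(n)$. The three determinants have product 1, so $\sum_l\beta_l=0$.

Take two lines from different families, say those with first index $i$ and with second index $j$. If $i+j\le N$, we can transfer any amount $\theta$ from one $\beta$ to the other without changing the rest:

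- If $i+j<N$, multiply $\mathsf r_{i,j,N-1-i-j}$ by $\exp(\pm\theta)$.
- If $i+j=N$, multiply the frame vector at $(i,j,0)$, on the side $k=0$, by $\exp(\pm\theta)$.

First use transfers of the second kind to make $\beta_l=0$ on all lines of index greater than $N/2$. Each family has $\nu=\lfloor N/2\rfloor+1$ remaining lines, on which still $\beta_l=O(n)$. Let $\bar\beta_l$ be the mean of $\beta$ over the remaining lines in the family of $l$. For each pair $l,l'$ of remaining lines in different families, transfer
$$\frac{(\beta_l-\bar\beta_l)-(\beta_{l'}-\bar\beta_{l'})}{2\nu}+\frac{\bar\beta_l-\bar\beta_{l'}}{3\nu}=O(1)$$
from $l$ to $l'$. The total leaving $l$ is $\beta_l$, so all diagonal entries become 1.

Each coefficient has changed by a factor $\exp O(1)$, and each frame vector by a factor $\exp O(n)$. By the path expansion, (5) still holds with a larger $R$. ∎

## 5. The representation

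A Hitchin representation has a continuous equivariant flag curve $\mathcal F$. It sends attracting fixed points to attracting flags, and cyclically ordered tuples to positive tuples [La1, FG]. The eigenvalues of a lift of $\rho(\gamma)$ to $\mathrm{SL}_n(\mathbb R)$ all have the same sign [BD, §2].

We use the following form of the Bonahon–Dreyer parametrization [BD, Theorem 2 and §§3–4].

> Prescribe equivariantly a positive triple of flags, up to projective equivalence, for each triangle, and positive double ratios along each isolated leaf. Gluing the triples of a half-fan at $A$ produces a projective transformation that realizes $a_A$ and fixes the flag at $A$. Suppose the moduli of its eigenvalues on the successive quotients of this flag are strictly decreasing, with the same ratios for the two half-fans. Then the data come from the flag curve of a Hitchin representation.

The two hypotheses are the closed leaf inequalities and equalities of [BD].

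For each of the finitely many orbits of triangles, choose a frame as in Proposition 9. Put
$$D=\mathrm{diag}\big(\exp(n^2(\tfrac12-x_i))\big)_{0\le i\le N},\qquad [Q:Q']=|Q\setminus Q'|-|Q'\setminus Q| .$$
Note that $\det D=1$.

Let $e$ be an isolated leaf with a chosen endpoint $A$. Co-orient $e$ with $A$ on the left, index bases from $A$, and regard cuts of $P_e$ as sets of unoriented lifts of $c$. Each triangle $T$ adjacent to $e$ determines a cut $Q_T$, consisting of the lifts that turn around $A$ in $T$.

We want bases $b(e,Q)$, defined up to a common scalar and the signs of their vectors, such that $b(e,Q_T)$ is the basis given by the frame of $T$, and
$$b(e,Q')=b(e,Q)\,D^{[Q:Q']}.\tag{6}$$
Choosing the other endpoint of $e$ reverses the indices and complements the cuts, which leaves (6) unchanged. Condition (6) prescribes the diagonal matrix that compares the frames of the two triangles adjacent to $e$. Equivalently, it prescribes the positive double ratios along $e$.

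A basis $b(e,Q)$ induces a basis of the graded space of the flag at $A$. The frames have unit diagonals, so within one half-fan this graded basis depends only on $Q$, and it transforms by (6). Since $[Q:a_AQ]=\iota(a,c)$, the holonomy of each half-fan acts on the graded space by $D^{\iota(a,c)}$, up to signs and a scalar.

As $\iota(a,c)>0$, the quoted theorem gives a Hitchin representation $\rho$. It satisfies
$$\ell_1^\rho(a^{\pm1})=\tfrac12n^2\iota(a,c).\tag{7}$$

In a left passage across $\tilde a$, the graded basis attached to $Q$ is multiplied by a positive diagonal matrix $E$. Up to a scalar, $E$ is independent of $Q$ and $A$.

We can bend $\rho$ along $a$, conjugating the group of one side by a positive diagonal matrix in the eigenbasis of $\rho(a)$. This is a continuous deformation, so $\rho$ remains Hitchin. It preserves all the data above and changes $E$ arbitrarily. We arrange that
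$$\log E_{ii}=\begin{cases}n^2\omega^+(x_i)&i\text{ even},\\ -n^2\omega^-(x_i)&i\text{ odd}.\end{cases}\tag{8}$$
Since $\omega^\pm\ge0$, we have $\log E_{ii}\le n^2\omega^+(x_i)$, with equality for even $i$. Right passages use $E^{-1}$. It satisfies the same inequality for $\omega^-$, with equality for odd $i$.

Finally we fix signs. On a co-oriented leaf, choose the signs of the basis so that the line of $\mathcal F(y)$ has coordinates of one sign for all $y$ in the forward arc. This is possible by transversality and continuity, and the choice is continuous in the leaf.

The side basis of an array has this property for the co-orientation entering the triangle. Positivity of the double ratios says that the opposite co-orientation requires alternating signs. By the sign rule of §4, the change of signed bases across a turn $t=(e,f)$ is therefore the nonnegative matrix $M_t=M^{ef}$, up to a scalar.

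## 6. The top eigenvalue

If the axis of $\gamma\in\Sigma$ is a lift of $a$, then (7) gives the assertion of Theorem 3. So assume it is not. Co-orient the leaves that the axis crosses by its direction.

For each box $P$ met along the axis, put $Q_P=\{\xi<\gamma^+\}$, where $\gamma^+$ is the attracting fixed point. Write $\Phi_e(x)=\Phi_e(Q_e,x)$. Let $b_e$ be the signed basis $b(e,Q_e)$, indexed from the left.

### Turns

For a left turn $t=(e,f)$ of the axis we have $Q_e=Q_t\subset Q_f$. Put
$$F=P_t\setminus Q_t,\qquad F'=Q_f\setminus Q_t,\qquad r_t=|F|,\qquad k_t=|F'|.$$
By (6), $b_f=b_e\,D^{-r_t}M_tD^{r_t-k_t}$ up to a scalar. Accordingly, define the weight
$$W_t(x,y)=U_t(x,y)-r_t(y-x)-k_t(\tfrac12-y)\qquad(x\le y).$$
By Proposition 9, $n^{-2}$ times the logarithm of the $(i,j)$ entry of this matrix is at most $W_t(x_i,x_j)+\varepsilon_2+O(1/n)$. When $R\le i\le j\le N-R$, it is at least $W_t(x_i,x_j)-\varepsilon_1-O(1/n)$.

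Summing over one period of the axis gives
$$\sum_tk_t=\iota(c,\gamma).\tag{9}$$
To see this, take a lift of $c$ that crosses the axis. The two geodesics cross a common leaf, since any two pairs of sides of a triangle overlap. Their common leaves form a bounded interval along the axis. This interval is open and closed among the leaves crossed by the axis, because the lift shares no endpoint with a leaf. So it has a first leaf $f$, and $f$ is isolated. The number $k_t$ counts exactly the crossing lifts whose first common leaf is the exit side of $t$. This proves (9).

For either move $P\to P'$ of a left turn, set $\kappa_P=-\infty$ on $P'\setminus P$, and define the *penalty*
$$\Pi(x,z)=m_{Q_{P'}}\{\kappa_P<x,\ \kappa_{P'}>z\}+m_{P'\setminus Q_{P'}}\{\kappa_P>x,\ \kappa_{P'}<z\}\ \ge0.$$
Write $\Pi^{\rm s}$ for the split and $\Pi^{\rm m}$ for the merge.

**Lemma 13.** *For every left turn $t=(e,f)$ of the axis,*
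$$W_t(x,y)\le\tfrac12k_t+\Phi_e(x)-\Phi_f(y).\tag{10}$$
*There is a nondecreasing map $\phi_t:[0,1]\to[0,1]$, with $\phi_t(x)\ge x$, such that equality holds for $y=\phi_t(x)$.*

*Proof.* For two level functions $\kappa,\kappa'$ on the finite set $F$,
$$m_F\{\kappa>x,\kappa'<z\}=m_F\{\kappa<x,\kappa'>z\}+m_F\{\kappa'<z\}-m_F\{\kappa<x\}.$$
Apply this to both moves. For $x\le z\le y$ we get
$$\begin{aligned}\Pi^{\rm s}(x,z)+\Pi^{\rm m}(z,y)={}&C_t^{\rm s}(x,z)+C_t^{\rm m}(z,y)+m_F\{\kappa_f<y\}-m_F\{\kappa_e<x\}\\&+k_t-m_{F'}\{\kappa_f<y\}.\end{aligned}$$
By (4) and (P3),
$$\begin{aligned}C_t^{\rm s}(x,x)&=\Phi_e(x)+m_F\{\kappa_e<x\}-r_tx,\\ -C_t^{\rm m}(y,y)&=\Phi_f(y)+m_F\{\kappa_f<y\}-m_{F'}\{\kappa_f<y\}-(r_t-k_t)y .\end{aligned}$$
Combining these identities and maximizing over $z$ gives
$$W_t(x,y)=\tfrac12k_t+\Phi_e(x)-\Phi_f(y)-\min_{x\le z\le y}\big(\Pi^{\rm s}(x,z)+\Pi^{\rm m}(z,y)\big).$$
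This proves (10).

For either move, let $\phi(x)$ be the supremum of $x$ and of the levels $\kappa_{P'}(p)$, where $p$ ranges over the particles of $Q_{P'}$ with $\kappa_P(p)<x$. This function is nondecreasing, and the first term of $\Pi(x,\phi(x))$ vanishes.

For the second term, let $p'$ be a particle of $P'\setminus Q_{P'}$ with $\kappa_P(p')>x$. Then $p'$ belongs to $P$, and $\kappa_{P'}(p')>x$ by (P2). For $p$ as above, we have $\xi(p)<\xi(p')$. If $p$ belongs to $P$, then (P2) gives $\kappa_{P'}(p)\le\kappa_{P'}(p')$. If $p$ was added by the merge, then $\eta(p)>\eta(p')$, and (P1) gives the same inequality.

So $\kappa_{P'}(p')\ge\phi(x)$, and $\Pi(x,\phi(x))=0$. Let $\phi_t$ be the composite of the maps of the two moves. ∎

### Crossing the closed leaf

Near each crossing with a lift $\tilde a$, the axis makes infinitely many turns around the vertex $A$. Enclose each such crossing, $\gamma$-periodically, in a passage $(e,f)$, which we call a *gap*.

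Choose the gaps disjoint and so narrow that $k_t=0$ for all turns inside them, which is possible by (9). Require also that the turn just before each gap goes around the same vertex. One period of the axis now consists of finitely many gaps and finitely many *retained* turns.

In a left gap we have $Q_e=Q_f$, since a strand in the difference would be counted by some $k_t$. So (2) gives
$$\omega^+(x)=\Phi_e(x)-\Phi_f(x)-m_{Q_e}\{\kappa_e<x<\kappa_f\}.\tag{11}$$

Normalize the bases on each side of $\tilde a$ to have constant graded basis at $A$. By continuity of $\mathcal F$, they converge as the leaves approach $\tilde a$. Hence, up to a scalar, $b_f=b_eG$ with
$$G=G'EG'',$$
where $G'$ and $G''$ are convergent products of the nonnegative unipotent matrices $D^{-r_t}M_tD^{r_t}$. In particular $G_{ii}=E_{ii}$. Each time the turn $t$ moves one period of the half-fan towards $\tilde a$, the number $r_t$ increases by $\iota(a,c)$.

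**Lemma 14.** *If $r_t\ge B+3\Lambda$ for all turns in a left gap $(e,f)$, then*
$$n^{-2}\log G_{ij}\le\Phi_e(x_i)-\Phi_f(x_j)+O(1/n)\qquad(i\le j).$$

*Proof.* By (5) and the bound $V_t(x,y)\le B(y-x)$, each off-diagonal entry of $D^{3\Lambda-r_t}M_tD^{r_t-3\Lambda}$ is at most $\exp\big(n(R+B+3\Lambda-r_t)\big)$. The diagonal entries are 1. Since $r_t$ grows linearly, the product of the row-sum norms of these matrices is $\exp O(n)$. Thus
$$G'_{ij},\ G''_{ij}\le\exp\big(O(n)-3\Lambda n^2(x_j-x_i)\big).$$
By (8), and because $\omega^+$ is $2\Lambda$-Lipschitz,
$$n^{-2}\log G_{ij}\le\omega^+(x_i)-\Lambda(x_j-x_i)+O(1/n).$$
Now apply (11) and the fact that $\Phi_f$ is $\Lambda$-Lipschitz. ∎

### Proof of Theorem 3

A *closed path* assigns a level in $[0,1]$, periodically, to each leaf bounding a retained turn or a gap. The level must not decrease at a left turn, must not increase at a right turn, and must be constant across a gap. The *weight* of the path is the sum over one period of the $W_t$ at retained turns and the $\omega^\pm$ at gaps, with the mirror convention.

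**A nearly optimal path.** Compose the maps $\phi_t$ and their mirror images around one period, using the identity at gaps. The result is a nondecreasing self-map of $[0,1]$, so it has a fixed point. This gives a closed path with equality in (10) at every retained turn.

The terms $\Phi_e$ telescope. By (9), (11) and Lemma 7(b), the weight of this path exceeds $\frac12\iota(c,\gamma)-\varepsilon$ if the gaps are narrow enough.

Both left and right retained turns occur. Otherwise all leaves crossed by the axis would share an endpoint, which $\gamma$ would fix. So the convex set of closed paths contains a *strict* path, meaning one whose levels lie in $(0,1)$ and change at every retained turn. Strict paths are therefore dense. By continuity, some strict path has weight greater than $\frac12\iota(c,\gamma)-\varepsilon$.

**The order of choices.**

1. For each $\gamma\in\Sigma$ under consideration, fix gaps and a strict path as above. Let $q_1$ bound the number of retained turns in a period.
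2. Apply Proposition 9 with $\varepsilon_1=\varepsilon/q_1$, and take one constant $B$ for all triangles.
3. For each $\gamma$, choose a second system of gaps in which $r_t\ge B+3\Lambda$ throughout. Let $q_2$ bound the number of retained turns in a period for these systems.
4. Put $\varepsilon_2=\varepsilon/q_2$. For all large $n$, construct $\rho$ as in §5.

**The estimates.** Multiply the turn and gap matrices over one period. The product $Z$ is a nonnegative matrix representing $\rho(\gamma)$. The turn matrices have determinant 1. Since $a$ separates $S$, the matrices $E$ and $E^{-1}$ occur equally often, so $\det Z=1$. The eigenvalues of $Z$ have a common sign, and therefore
$$\ell_1^\rho(\gamma)=\log\operatorname{tr}Z+O(\log n).$$
For either system of gaps, $\operatorname{tr}Z$ is a sum of $n^{O(1)}$ nonnegative terms, indexed by the closed paths with levels in $\{x_0,\dots,x_N\}$.

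Use the second system of gaps for the upper bound. By (9), (10) and Lemma 14, every term is at most $\exp\big(n^2(\frac12\iota(c,\gamma)+\varepsilon)+O(n)\big)$.

Use the first system for the lower bound. Round the strict path to the grid, moving each level by $O(1/n)$ and choosing at each gap the parity that gives equality in (8). For large $n$ the result is still a closed path, and its indices lie in $[R,N-R]$. Its term is at least $\exp\big(n^2(\frac12\iota(c,\gamma)-2\varepsilon-o(1))\big)$.

Thus $\big|n^{-2}\ell_1^\rho(\gamma)-\frac12\iota(c,\gamma)\big|\le3\varepsilon$ for all $\gamma\in\Sigma$ and all large $n$. Since $\varepsilon$ was arbitrary, Theorem 3 follows. ∎
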